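\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ra}{\rightarrow}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\vg}{\mathrm{vg}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Ad}{Ad}
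\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{Local systems of large Shafarevich dimension\\ and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By work of Simpson and Corlette--Simpson, a Zariski dense local system of rank two comes either from a curve or from a Shimura variety. We extend this dichotomy to all ranks: a Zariski dense $\SL_n$-local system on a smooth projective variety either has Shafarevich dimension at most $n-1$, or comes from a Shimura variety and is of geometric origin. A similar statement holds for every simple group. We also show that the period map of a complex variation of Hodge structure with simple monodromy group has algebraic general fibres, unless it is obtained from a map to a Shimura variety by projecting to one factor of a reducible Hermitian symmetric domain.
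\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Local systems on a smooth complex projective variety $X$ are subject to strong restrictions. The following ones form the background of this paper.
\begin{itemize}
\item Every representation of $\pi_1(X)$ in a reductive group deforms to a complex variation of Hodge structure. In particular, rigid semisimple local systems are variations of Hodge structure \cite{Sim92}. The same holds on quasi-projective varieties \cite{Moc06}; see \cite{Bak26} for a recent account of that setting.
\item Irreducible local systems of finite determinant without infinitesimal deformations are defined over rings of algebraic integers \cite{EG18} \cite{KP22}.
\item A representation $\rho$ has a Shafarevich map, a rational fibration which contracts the subvarieties through a very general point on which $\rho$ has finite monodromy \cite{Cam94} \cite{Kol93}. The dimension $\delta(\rho)$ of its base, the \emph{Shafarevich dimension}, counts the variables on which $\rho$ really depends.
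\end{itemize}

It is much harder to say where a given local system comes from. The main prediction is due to Simpson \cite{Sim92}.

\begin{conj}\label{conj:simpson}
A rigid irreducible local system of finite determinant on a smooth projective variety is of geometric origin: on a dense open set, it is a direct factor of the cohomology of a smooth projective family.
\end{conj}

In rank two, the conjecture follows from a complete classification. The next theorem collects this classification and what is known of it in higher rank.

\begin{theo}[Simpson \cite{Sim91} \cite{Sim92}, Corlette--Simpson \cite{CS08}, Zuo \cite{Zuo94}, Jost--Zuo \cite{JZ00}, Langer--Simpson \cite{LS18}]\label{theo:known}
Let $X$ be smooth projective and let $\rho:\pi_1(X)\ra \SL_n(\BC)$ have Zariski dense image.
\begin{enumerate}[label={\upshape(\roman*)}]
\item If $n=2$, then $\rho$ is projectively a pullback from an orbifold curve or from a Shimura variety uniformised by a polydisc.
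\item If $\delta(\rho)\geq n$, then $\rho$ is rigid and integral.
\item If $n=3$ and $\rho$ is rigid and integral, then $\rho$ is of geometric origin.
\end{enumerate}
\end{theo}

The problem we consider is to extend (i) to all ranks. By (ii), a local system with $\delta(\rho)\geq n$ is a factor of an integral variation of Hodge structure. This does not yet give an algebraic source for $\rho$, since period domains are usually not Hermitian. We show that in this situation they always are.

\begin{theo}[\ref{cor:SLn}]\label{theo:intro_SLn}
Let $X$ be smooth projective, let $n\geq 2$, and let $\rho:\pi_1(X)\ra \SL_n(\BC)$ have Zariski dense image. Then at least one of the following holds.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\delta(\rho)\leq n-1$.
\item On a finite \'etale cover of $X$, the projectivisation of $\rho$ is the pullback of a tautological representation along a morphism to a Shimura variety, and $\rho$ is a direct factor of the cohomology of an abelian scheme.
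\end{enumerate}
If $\delta(\rho)=n-1$ and $\rho$ is rigid and integral, then {\upshape(ii)} holds as well.
\end{theo}

In particular, Conjecture~\ref{conj:simpson} is true for Zariski dense local systems of any rank $n$ with $\delta(\rho)\geq n$. The theorem has a version for every simple adjoint group $G$. Write $d(G)$ for the smallest dimension of a flag variety $G/Q$ with $Q\neq G$.

\begin{theo}[\ref{theo:projective}]\label{theo:intro_G}
Let $X$ be smooth projective and let $\rho:\pi_1(X)\ra G(\BC)$ have Zariski dense image. If $\delta(\rho)\geq d(G)$ and $\delta(\rho)>\rk G$, then $\rho$ comes from a Shimura variety.
\end{theo}

The same method answers a question about period maps. When the monodromy of a variation of Hodge structure is not discrete, the fibres of its period map need not be algebraic. The standard example is the foliation of a Hilbert modular surface defined by one of the two projections of the bidisc. We prove that every example is of this kind.

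\begin{theo}[\ref{theo:fibres}]\label{theo:intro_fibres}
Let $X$ be smooth quasi-projective. Let $\rho:\pi_1(X)\ra G(\BC)$ be Zariski dense, quasi-unipotent at infinity and of Hodge type, with non-constant period map $\varphi$. Then exactly one of the following holds.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The fibre of $\varphi$ through a very general point is algebraic.
\item The fibre of $\varphi$ through a very general point is Zariski dense in $X$. A finite \'etale cover of $X$ maps to a Shimura variety $\Lambda\backslash(D_1\times D')$ with $\dim D'>0$, and $\varphi$ is the induced map to $D_1$. It is generically a submersion.
\end{enumerate}
\end{theo}

This describes the foliations of a projective manifold which are transversely modelled on an irreducible bounded symmetric domain, with Zariski dense monodromy (Corollary~\ref{cor:foliations}). For the disc, such a description follows from \cite{CS08} and enters Touzet's classification \cite{Tou16}. Domains of higher dimension occur in the work of Claudon and Touzet \cite{CT}.

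The new ingredients are two inequalities for a Zariski dense representation of Hodge type. If the Hodge structure on the Lie algebra $\fg$ has a component $\fg^p\neq 0$ with $|p|\geq 2$, then
\[
\delta(\rho)<d(G).
\]
If the period map is not constant and $H^1(X,\fg_\rho)\neq 0$, then
\[
\delta(\rho)\leq d(G).
\]
As $\delta(\rho)$ does not change under Galois conjugation, the first inequality controls all the conjugates of a rigid representation at once. For $\SL_3$ it says that Zariski dense variations with Hodge numbers $(1,1,1)$ come from curves, which is the central point of \cite{LS18}.

Both inequalities follow from the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. Unlike the theorem of Bakker and Tsimerman \cite{BT19}, it requires no integral structure. The idea that Griffiths transversality forces intersections to have excess dimension is used by Baldi, Klingler and Ullmo for Hodge loci \cite{BKU24}; we apply it to orbits of parabolic subgroups, which pass through every point. Ax--Schanuel theorems and Galois conjugate variations are also combined in the work of Baldi and Ullmo on ball quotients \cite{BU23}.

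We do not prove Conjecture~\ref{conj:simpson} for small $\delta(\rho)$, where non-Hermitian variations do occur. We also state Theorems~\ref{theo:intro_SLn} and~\ref{theo:intro_G} only for projective varieties. These two theorems use the factorisation results of Zuo and Jost--Zuo; Theorem~\ref{theo:intro_fibres} is independent of them.

\subsection*{Structure of this paper}

Section~\ref{sec:shaf} defines $\delta(\rho)$ and describes the monodromy of subvarieties through a very general point (Corollary~\ref{cor:dense}).

Section~\ref{sec:horizontal} bounds $\delta(\rho)$ in the presence of an equivariant map to a homogeneous space which is tangent to an invariant distribution (Proposition~\ref{prop:bound}). The two inequalities above are special cases (Propositions~\ref{prop:level} and~\ref{prop:H1}).

Section~\ref{sec:shimura} constructs the morphism to a Shimura variety (Proposition~\ref{prop:criterion}) and proves Theorems~\ref{theo:intro_SLn} and~\ref{theo:intro_G}. Section~\ref{sec:fibres} treats the fibres of period maps.

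Appendix~\ref{sec:AS} contains a proof of the form of the Ax--Schanuel theorem that we use.

\section*{Background, conventions and notations}
\addcontentsline{toc}{section}{Conventions and notations}

\subsection*{Varieties and groups}

Varieties are defined over $\BC$. Throughout, $X$ is a smooth connected quasi-projective variety, $\wX$ is its universal cover and $\pi=\pi_1(X)$. The \emph{monodromy on} an irreducible subvariety $Z$ of a representation of $\pi$ is the image of $\pi_1(Z^\sm)$, which is well defined up to conjugation. It does not change if $Z$ is replaced by a dense open subset. We recall that a dominant morphism of smooth connected varieties has image of finite index on fundamental groups.

The letter $G$ denotes a connected simple algebraic group over $\BC$ with trivial centre, and $\fg$ is its Lie algebra. The number $d(G)$ is the smallest codimension of a proper parabolic subgroup. Its values are as follows.
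\[
\begin{array}{c|cccccccc}
G & A_m & B_m,\ C_m & D_m & E_6 & E_7 & E_8 & F_4 & G_2\\ \hline
d(G) & m & 2m-1 & 2m-2 & 16 & 27 & 57 & 15 & 5
\end{array}
\]

\subsection*{Representations}

Unless otherwise stated, $\rho:\pi\ra G(\BC)$ is a homomorphism with Zariski dense image. We write $\fg_\rho$ for the local system defined by $\Ad\circ\rho$; it is irreducible. We say that $\rho$ is
\begin{itemize}
\item \emph{rigid} if its conjugacy class is open in $\Hom(\pi,G)$, which is the case when $H^1(X,\fg_\rho)=0$;
\item \emph{integral} if $\tr\Ad\rho(\gamma)$ is an algebraic integer for all $\gamma\in\pi$;
\item \emph{quasi-unipotent at infinity} if the local monodromies of $\fg_\rho$ along the boundary of a normal crossing compactification are quasi-unipotent;
\item \emph{of Hodge type} if $\fg_\rho$ underlies a polarisable complex variation of Hodge structure.
\end{itemize}
For a representation in $\SL_n$, these terms refer to its projectivisation. The group $\Aut(\BC)$ acts on representations through the split $\BQ$-form of $G$. This action preserves Zariski density and the first three properties. We use the following three theorems.

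\begin{theo}[Simpson {\cite[\S 4]{Sim92}}, Mochizuki {\cite[Chapter 10]{Moc06}}]\label{theo:SM}
If $\rho$ is rigid, then it is of Hodge type.
\end{theo}

\begin{theo}[Klevdal--Patrikis \cite{KP22}, extending Esnault--Groechenig \cite{EG18}]\label{theo:KP}
If $\rho$ is quasi-unipotent at infinity and $H^1(X,\fg_\rho)=0$, then $\rho$ is integral.
\end{theo}

The hypothesis in \cite{KP22} is the vanishing of the first intersection cohomology group of a compactification, which is a subspace of $H^1(X,\fg_\rho)$.

\begin{theo}[Zuo \cite{Zuo94} {\cite[Chapter 4]{Zuo99}}, Jost--Zuo \cite{JZ00}]\label{theo:JZ}
Let $X$ be projective. Assume either that $\rho$ is not rigid, or that it is defined over a number field $L$ and unbounded in $G(L_v)$ for some finite place $v$. Then there are a smooth projective variety $X'$, a generically finite surjection $X'\ra X$ and a surjection $X'\ra Y$ with $\dim Y\leq \rk G$, such that $\rho$ has finite monodromy on the components of a general fibre of $X'\ra Y$.
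\end{theo}

\subsection*{Variations of Hodge structure}

Let $V$ be a polarisable variation of Hodge structure on $X$ which is quasi-unipotent at infinity. We give the flat bundle $(\CV,\nabla)$ its algebraic structure with regular singularities \cite{Del70}. We use the following standard facts.
\begin{itemize}
\item The Hodge bundles $F^p\CV$ are algebraic subbundles \cite{Sch73}.
\item The ``theorem of the fixed part'': the Hodge components of a global flat section are flat \cite{Sch73} \cite{Del87}. Hence a variation with finite monodromy has constant period map, and the variation on an irreducible local system is unique up to a shift of indices.
\item If $V$ is real of weight $0$, then $H^1(X,V)$ carries a real mixed Hodge structure of weights $\geq 1$. The subspace $F^pH^1(X,V_\BC)$ lies in the image of the hypercohomology of the algebraic complex
\[
F^p\CV\ra \Omega^1_X\otimes F^{p-1}\CV\ra \Omega^2_X\otimes F^{p-2}\CV\ra\cdots
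\]
(see \cite{Sai90}).
\end{itemize}

\section{The Shafarevich dimension}\label{sec:shaf}

The content of this section goes back to Campana \cite{Cam94} and Koll\'ar \cite{Kol93}. We do not need the Shafarevich map itself, so we define $\delta(\rho)$ directly.

\subsection{Definitions}

\begin{defi}
A \emph{family of subvarieties} of $X$ consists of a smooth connected variety $B$ and a locally closed subvariety $\CZ\subset B\times X$ such that $\CZ\ra B$ is smooth and is a topologically locally trivial fibration with non-empty connected fibres. The family is \emph{covering} if $\CZ\ra X$ is dominant.
\end{defi}

All the fibres of a family have the same monodromy, up to conjugation.

\begin{defi}\label{def:delta}
The \emph{Shafarevich dimension} $\delta(\rho)$ of a representation $\rho$ of $\pi$ is the smallest codimension in $X$ of the fibres of a covering family on whose fibres $\rho$ has finite monodromy.
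\end{defi}

\begin{remark}\label{rmk:invariance}
The family of points shows that $\delta(\rho)\leq\dim X$. The number $\delta(\rho)$ is invariant under $\Aut(\BC)$ and under composition with an isogeny. It is also unchanged when $X$ is replaced by a dense open subset, since a covering family can be restricted to that subset after shrinking $B$.
\end{remark}

\subsection{Very general subvarieties}

\begin{lemma}\label{lem:vg}
There is a subset $X^\vg\subset X$, the complement of countably many proper closed subvarieties, such that every irreducible closed subvariety $Z$ meeting $X^\vg$ has the following properties.
\begin{enumerate}[label={\upshape(\roman*)}]
\item \label{vg_normal} The image of $\pi_1(Z^\sm)$ in $\pi$ is normalised by a subgroup of finite index.
\item \label{vg_codim} If a representation $\rho$ has finite monodromy on $Z$, then $\codim Z\geq\delta(\rho)$.
\end{enumerate}
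\end{lemma}

\begin{proof}
The Hilbert scheme of a projective compactification of $X$ has countably many components. By generic smoothness, generic topological triviality \cite{Ver76} and noetherian induction, there are countably many families $\CZ_i\ra B_i$ such that each irreducible closed subvariety of $X$ has a dense open subset which is a fibre of one of them. Let $X^\vg$ be the complement of the closures of the images of those $\CZ_i$ which are not covering.

If $Z$ meets $X^\vg$, then a dense open subset of $Z$ is a fibre of a covering family $\CZ_i$. This gives \ref{vg_codim}. The image of the fundamental group of this fibre is normal in $\pi_1(\CZ_i)$, and the image of $\pi_1(\CZ_i)$ has finite index in $\pi$. This gives \ref{vg_normal}.
\end{proof}

We apply the lemma to $G$ and to the semidirect product $\fg\rtimes G$, in which $\fg$ is a vector group with the adjoint action. Both groups are connected and have perfect Lie algebra.

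\begin{cor}\label{cor:dense}
Let $H$ be $G$ or $\fg\rtimes G$, and let $\tau:\pi\ra H(\BC)$ be a Zariski dense homomorphism which lifts $\rho$. Let $Z$ be an irreducible closed subvariety which meets $X^\vg$ and has $\codim Z<\delta(\rho)$. Then the monodromy of $\tau$ on $Z$ is Zariski dense in $H$.
\end{cor}

\begin{proof}
Let $M$ be its Zariski closure. Subgroups of finite index of $\pi$ have dense image in $H$, so $M$ is normal in $H$ by Lemma~\ref{lem:vg}~\ref{vg_normal}. The image of $M$ in $G$ is infinite by Lemma~\ref{lem:vg}~\ref{vg_codim}, hence equal to $G$. If $H=\fg\rtimes G$, then $M$ also contains the commutator subgroup $[M,\fg]=\fg$. In both cases $M=H$.
\end{proof}

\section{Horizontal maps}\label{sec:horizontal}

\subsection{A dimension bound}

Let $H$ be a connected linear algebraic group with Lie algebra $\fh$, and let $\tau:\pi\ra H(\BC)$ be a homomorphism. Let $\pi$ act on $\wX\times H$ by $\gamma(x,h)=(\gamma x,\tau(\gamma)h)$. The quotient $\CP_\tau$ is a principal $H$-bundle on $X$, with flat connection form $\omega=h^{-1}dh$.

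\begin{defi}\label{def:developing}
Let $H_0\subset H$ be a closed subgroup. A $\tau$-equivariant holomorphic map $\varphi:\wX\ra H/H_0$ is an \emph{algebraic developing map} if $\CP_\tau$ has a structure of algebraic principal bundle for which the form $\omega$ and the map
\[
\Phi:\CP_\tau\ra H/H_0,\qquad [x,h]\mapsto h^{-1}\varphi(x),
\]
are both algebraic.

Let $\ff\subset\fh$ be a subspace which is stable under $\Ad H_0$ and contains the Lie algebra $\fh_0$ of $H_0$. We say that $\varphi$ is \emph{$\ff$-horizontal} if $h^{-1}dh$ takes values in $\ff$ for every local holomorphic lift $h$ of $\varphi$ to $H$.
\end{defi}

By the assumptions on $\ff$, it is enough to check horizontality on one lift near each point.

\begin{prop}\label{prop:bound}
Let $H$ and $\tau$ be as in Corollary~\ref{cor:dense}, and let $\varphi:\wX\ra H/H_0$ be an $\ff$-horizontal algebraic developing map. Let $R\subset H$ be a connected closed subgroup whose Lie algebra $\fr$ satisfies $\fr+\ff\neq\fh$. Then
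\[
\delta(\rho)\leq \dim(\fr+\ff)-\dim(\fr+\fh_0).
\]
\end{prop}

\begin{proof}
Write $c$ for the right-hand side. Consider the complex manifold
\[
I=\{(x,h)\in\wX\times H\ |\ \varphi(x)=hH_0\},
\]
of dimension $\dim X+\dim\fh_0$, and the map
\[
\psi:I\ra H/R,\qquad (x,h)\mapsto hR.
\]
On $I$ the form $h^{-1}dh$ takes values in $\ff$. Hence $\psi$ has rank at most $\dim(\fr+\ff)-\dim\fr$ everywhere.

The locus where $\psi$ has maximal rank is open, the map $I\ra X$ is open, and $X^\vg$ is dense by Baire's theorem. We can thus choose a point $(x_0,h_0)$ of maximal rank which lies above $X^\vg$. Near this point, the fibre $I'$ of $\psi$ is a submanifold with tangent bundle $\ker d\psi$, and
\[
\dim I'\geq\dim X+\dim\fh_0+\dim\fr-\dim(\fr+\ff).
\]
At each point of $I'$, the kernel of the differential of the projection $I'\ra\wX$ is identified with $\fh_0\cap\fr$. This projection therefore has constant rank. It maps a small neighbourhood of $(x_0,h_0)$ onto a connected submanifold $U\subset\wX$ through $x_0$, with
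\begin{equation}\label{eq:lower}
\dim U=\dim I'-\dim(\fh_0\cap\fr)\geq\dim X-c.
\end{equation}
By construction, $\varphi(U)$ is contained in the locally closed subvariety $Y=h_0RH_0/H_0$ of $H/H_0$. Since $\fr+\ff\neq\fh$, we have
\[
\codim Y=\dim\fh-\dim(\fr+\fh_0)>c.
\]

Let $Z$ be the Zariski closure of the image of $U$ in $X$. It is irreducible, meets $X^\vg$, and has codimension at most $c$. Suppose that $c<\delta(\rho)$. By Corollary~\ref{cor:dense}, the monodromy of $\tau$ on $Z$ is Zariski dense. Replace $U$ by a small ball in $U$ which lies above $Z^\sm$; this ball is still Zariski dense in $Z$. Theorem~\ref{theo:AS}, applied on $Z^\sm$, gives
\[
\dim U\leq\dim Z-\codim Y<\dim X-c.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\subsection{The level of a variation}

We first recall the structure of representations of Hodge type (compare \cite[\S 4]{Sim92}).

\begin{lemma}\label{lem:real_form}
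Assume that $\rho$ is of Hodge type and quasi-unipotent at infinity. After a shift of indices, the Hodge decompositions $\fg=\bigoplus_p\fg^p_x$, for $x\in\wX$, are gradings of the Lie algebra $\fg$. There is a unique real form $G_\BR$ of $G$ which contains $\rho(\pi)$. Its conjugation exchanges $\fg_x^p$ and $\fg_x^{-p}$, and the automorphism equal to $(-1)^p$ on $\fg^p_x$ is a Cartan involution.
\end{lemma}

\begin{proof}
The Lie bracket spans the space of $G$-equivariant maps $\Lambda^2\fg\ra\fg$. By the theorem of the fixed part it is homogeneous, and we shift the indices so that it has degree $0$. The Killing form $\kappa$ then pairs $\fg^p_x$ with $\fg^{-p}_x$.

Write the flat Hermitian form which polarises the variation as $\kappa(u,sv)$. The map $s$ is antilinear, commutes with $\rho(\pi)$, and sends $\fg^p_x$ to $\fg^{-p}_x$. The map $(u,v)\mapsto s^{-1}[su,sv]$ is again equivariant, so after multiplying $s$ by a scalar we may assume that $s$ preserves the bracket. Then $s^2$ is a scalar automorphism of $\fg$, so $s^2=1$. Thus $s$ defines a real form containing $\rho(\pi)$, which is unique by Zariski density. Finally, $\kappa(u,sv)$ is Hermitian, hence a real multiple of the polarisation. This gives the last assertion.
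\end{proof}

In particular, $\fg_\rho$ is the complexification of a polarised real variation of weight $0$. Fix a base point of $\wX$ and drop it from the notation. Put $F^p=\bigoplus_{i\geq p}\fg^i$, and let $P$ be the parabolic subgroup with Lie algebra $F^0$. The Hodge filtration defines the \emph{period map}
\[
\varphi:\wX\ra G/P.
\]
It is an algebraic developing map because the Hodge bundles are algebraic. It is $F^{-1}$-horizontal by Griffiths transversality. It takes values in an open orbit $D$ of the identity component $G_\BR(\BR)^+$, the \emph{period domain}.

The \emph{level} of $\rho$ is the largest $p$ with $\fg^p\neq 0$. The level is $0$ exactly when $P=G$. By Zariski density, this is equivalent to $\varphi$ being constant. If the level is at most $1$, then $D$ is the symmetric space of $G_\BR$, and it is a Hermitian symmetric domain or a point \cite[\S 1.1]{Del79}.

\begin{lemma}\label{lem:parabolic}
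Let $\ell$ be the level. There is a parabolic subgroup $Q\subset G$ of codimension $d(G)$ whose Lie algebra satisfies $\fq+F^{1-\ell}\neq\fg$.
\end{lemma}

\begin{proof}
Choose a maximal torus which contains the cocharacter defining the grading. Choose a Borel subgroup containing this torus for which all positive roots have degree $\geq 0$. Take for $Q$ a parabolic subgroup of codimension $d(G)$ containing this Borel subgroup.

Let $\theta$ be the highest root. The root space $\fg_{-\theta}$ generates $\fg$ as a module over the Borel subalgebra. It therefore has the smallest degree, namely $-\ell$, and it is not contained in $\fq$. Both $\fq$ and $F^{1-\ell}$ are sums of weight spaces of the torus, so their sum does not contain $\fg_{-\theta}$.
\end{proof}

\begin{prop}\label{prop:level}
Assume that $\rho$ is of Hodge type, quasi-unipotent at infinity, and of level at least $2$. Then $\delta(\rho)<d(G)$.
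\end{prop}

\begin{proof}
Let $Q$ be as in Lemma~\ref{lem:parabolic}, so that $\fq+F^{-1}\neq\fg$. We apply Proposition~\ref{prop:bound} to the period map, with $H=G$, $H_0=P$, $\ff=F^{-1}$ and $R=Q$. It gives
\[
\delta(\rho)\leq\dim(\fq+F^{-1})-\dim(\fq+F^0)<\dim\fg-\dim\fq=d(G).\qedhere
\]
\end{proof}

\subsection{Infinitesimal deformations}

\begin{prop}\label{prop:H1}
Assume that $\rho$ is of Hodge type, quasi-unipotent at infinity, and of level at least $1$. If $H^1(X,\fg_\rho)\neq 0$, then $\delta(\rho)\leq d(G)$.
\end{prop}

\begin{proof}
The group $H^1(X,\fg_\rho)$ carries a real mixed Hodge structure of weights $\geq 1$. Its Hodge numbers are symmetric, so it has a non-zero class in $F^1$. We replace $X$ by a dense affine open subset. This does not change $\delta(\rho)$, and the class remains non-zero because the map on fundamental groups is surjective. The class is now represented by an algebraic form
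\[
\alpha\in H^0(X,\Omega^1_X\otimes F^0\CV),\qquad \nabla\alpha=0,
\]
where $\CV$ is the flat bundle attached to $\fg_\rho$.

We view $\alpha$ as a closed equivariant $\fg$-valued form on $\wX$, and choose a primitive $\nu:\wX\ra\fg$. Then
\[
\nu(\gamma x)=b(\gamma)+\Ad\rho(\gamma)\,\nu(x)
\]
for a cocycle $b:\pi\ra\fg$ which is not a coboundary. Put $H=\fg\rtimes G$ and $\tau=(b,\rho):\pi\ra H(\BC)$.

Let us check that $\tau$ is Zariski dense. Its closure $M$ surjects onto $G$, so $M\cap\fg$ is a $G$-stable subspace of $\fg$. If it were zero, then $M$ would be the graph of an algebraic cocycle $G\ra\fg$. Such a cocycle is a coboundary because $G$ is reductive, and $b$ would be one too. Hence $M=H$.

Let $H_0=\{0\}\rtimes P$. Then $H/H_0=\fg\times G/P$, and the map
\[
(\nu,\varphi):\wX\ra H/H_0
\]
is $\tau$-equivariant. To see that it is an algebraic developing map, identify $\CP_\tau$ with $\fg\times\CP_\rho$ by
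\[
[x,(u,g)]\mapsto (w,[x,g]),\qquad w=\Ad(g^{-1})(u-\nu(x)).
\]
The action of $H$ is algebraic in these coordinates. Let $\omega$ and $\Phi$ be the form and the map of Definition~\ref{def:developing} for $\CP_\rho$. Their counterparts for $\CP_\tau$ are
\[
\bigl(dw+[\omega,w]+\Ad(g^{-1})\alpha,\ \omega\bigr)\qquad\text{and}\qquad(-w,\Phi).
\]
Both are algebraic, since $\Ad(g^{-1})\alpha$ is the $\fg$-valued form on $\CP_\rho$ defined by the algebraic form $\alpha$.

Write $\fh=\fg\oplus\fg$, with the translations in the first summand, and put $\ff=F^0\oplus F^{-1}$. This subspace is stable under $H_0$ and contains $\fh_0=0\oplus F^0$. If $g$ is a local lift of $\varphi$, then $h=(\nu,g)$ is a local lift of $(\nu,\varphi)$, and
\[
h^{-1}dh=(\Ad(g^{-1})\alpha,\ g^{-1}dg)
\]
takes values in $\ff$. So $(\nu,\varphi)$ is $\ff$-horizontal.

Finally, let $Q$ be as in Lemma~\ref{lem:parabolic} and let $R=\fq\rtimes Q$. We have
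\[
\fr+\ff=(\fq+F^0)\oplus(\fq+F^{-1}),\qquad \fr+\fh_0=\fq\oplus(\fq+F^0).
\]
Since the level is at least $1$, we have $\fq+F^0\neq\fg$, and hence $\fr+\ff\neq\fh$. Proposition~\ref{prop:bound} gives
\[
\delta(\rho)\leq\dim(\fq+F^{-1})-\dim\fq\leq d(G).\qedhere
\]
\end{proof}

\begin{remark}
The bound of Proposition~\ref{prop:H1} is attained for $G=\PGL_n$. The variations of Deligne and Mostow \cite{DM86} on the moduli space of $n+2$ points on the line have rank $n$. Their period map to the ball is \'etale, so $\delta=n-1$. They deform when the weights of the points vary.
\end{remark}

\section{Representations of Shimura type}\label{sec:shimura}

\subsection{Definition and a criterion}

Let $F\subset\BR$ be a totally real number field and let $G_F$ be an $F$-form of $G$. The symmetric space of $G_F(F\otimes_\BQ\BR)$ is a product $\prod_\sigma D_\sigma$, indexed by the embeddings $\sigma:F\ra\BR$. Suppose that it is Hermitian, with a chosen invariant complex structure. If $\Lambda\subset G_F(F)$ is a torsion-free arithmetic subgroup contained in $G_F(F\otimes_\BQ\BR)^+$, then
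\[
S=\Lambda\backslash\prod_\sigma D_\sigma
\]
is a smooth quasi-projective variety, which we call a (connected) \emph{Shimura variety}. Its \emph{tautological representation} is the inclusion $\pi_1(S)=\Lambda\subset G_F(F)\subset G(\BC)$.

\begin{defi}
We say that $\rho$ is \emph{of Shimura type} if there are a connected finite \'etale cover $X'\ra X$ and a morphism $X'\ra S$ to a Shimura variety such that $\rho|_{\pi_1(X')}$ is conjugate to the pullback of the tautological representation.
\end{defi}

Once Proposition~\ref{prop:level} is available, the construction of $S$ follows the rank two case \cite{Sim92} \cite{CS08}.

\begin{prop}\label{prop:criterion}
Assume that $\rho$ is rigid, integral and quasi-unipotent at infinity, and that $\delta(\rho)\geq d(G)$. Then $\rho$ is of Shimura type. Moreover, the morphism $X'\ra S$ can be chosen so that the component of its lift $\wX\ra\prod_\sigma D_\sigma$ at the given embedding of $F$ is the period map of $\rho$.
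\end{prop}

\begin{proof}
Let $F$ be the field generated by the traces $\tr\Ad\rho(\gamma)$. It is algebraic over $\BQ$. It is also contained in a finitely generated field, because $\pi$ is finitely generated. So $F$ is a number field. By Vinberg's theorem \cite{Vin71}, a Zariski dense subgroup of an adjoint simple group is definable over its adjoint trace field. That is, there is an $F$-form $G_F$ of $G$ with $\rho(\pi)\subset G_F(F)$.

Let $\fg_F$ be its Lie algebra. By Burnside's theorem, $\Ad\rho(\pi)$ contains an $F$-basis of $\End_F(\fg_F)$. As all traces are integral, $\Ad\rho(\pi)$ lies in the $\mathcal{O}_F$-span of the dual basis for the trace form. Hence it spans an order, and it preserves a lattice in $\fg_F$. So $\rho(\pi)$ is contained in an arithmetic subgroup of $G_F(F)$.

Let $\sigma:F\ra\BC$ be an embedding, and let $\rho_\sigma$ be the resulting representation in $G_F\otimes_\sigma\BC$. Extending $\sigma$ to an automorphism of $\BC$, we see that $\rho_\sigma$ is Zariski dense, rigid and quasi-unipotent at infinity, with $\delta(\rho_\sigma)=\delta(\rho)$. By Theorem~\ref{theo:SM}, it is of Hodge type. By Lemma~\ref{lem:real_form}, its adjoint traces are real. Hence $F$ is totally real, and the real form given by that lemma is $G_F\otimes_\sigma\BR$.

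Since $\delta(\rho_\sigma)\geq d(G)$, Proposition~\ref{prop:level} shows that $\rho_\sigma$ has level at most $1$. Its period domain $D_\sigma$ is therefore the symmetric space of $G_F\otimes_\sigma\BR$, and is Hermitian. The period maps of the $\rho_\sigma$ define a holomorphic map
\[
\wX\ra\prod_\sigma D_\sigma.
\]
Choose a torsion-free arithmetic subgroup $\Lambda$ contained in $G_F(F\otimes_\BQ\BR)^+$. The subgroup $\rho^{-1}(\Lambda)$ has finite index in $\pi$; let $X'$ be the corresponding cover. The map above descends to a holomorphic map $X'\ra\Lambda\backslash\prod_\sigma D_\sigma$ which induces $\rho$ on fundamental groups. It is algebraic by Borel's theorem \cite{Bor72}.
\end{proof}

\subsection{Variations of Hodge structure}

\begin{theo}\label{theo:VHS}
Assume that $\rho$ is of Hodge type and quasi-unipotent at infinity, with non-constant period map. If $\delta(\rho)>d(G)$, then $H^1(X,\fg_\rho)=0$ and the conclusions of Proposition~\ref{prop:criterion} hold.
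\end{theo}

\begin{proof}
The vanishing follows from Proposition~\ref{prop:H1}. It implies that $\rho$ is rigid, and that $\rho$ is integral by Theorem~\ref{theo:KP}. So Proposition~\ref{prop:criterion} applies.
\end{proof}

\subsection{Local systems on projective varieties}

\begin{theo}\label{theo:projective}
Let $X$ be projective. If $\delta(\rho)\geq d(G)$ and $\delta(\rho)>\rk G$, then $\rho$ is of Shimura type.
\end{theo}

\begin{proof}
Suppose that the conclusion of Theorem~\ref{theo:JZ} holds. The image in $X$ of a component of a very general fibre of $X'\ra Y$ meets $X^\vg$, has codimension at most $\rk G$, and has finite monodromy. By Lemma~\ref{lem:vg}~\ref{vg_codim}, this contradicts $\delta(\rho)>\rk G$.

It follows that $\rho$ is rigid, and so conjugate to a representation defined over a number field. For the same reason, that representation is bounded at every finite place. Hence $\rho$ is integral, and Proposition~\ref{prop:criterion} applies.
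\end{proof}

The groups of type $G_2$, $F_4$ and $E_8$ have no non-compact Hermitian real form, so they have no representations of Shimura type. For these groups the theorem becomes an absolute bound.

\begin{cor}
Let $X$ be projective and let $G$ be of type $G_2$ (resp. $F_4$, $E_8$). Then $\delta(\rho)\leq 4$ (resp. $14$, $56$).
\end{cor}

We now deduce Theorem~\ref{theo:intro_SLn}.

\begin{cor}\label{cor:SLn}
Let $X$ be projective, let $n\geq 2$, and let $\rho:\pi\ra\SL_n(\BC)$ be Zariski dense. Assume either that $\delta(\rho)\geq n$, or that $\delta(\rho)=n-1$ and $\rho$ is rigid and integral. Then the projectivisation $\bar\rho$ of $\rho$ is of Shimura type. Moreover, there are a finite \'etale cover $X'\ra X$, an abelian scheme $a:A\ra X'$ and an integer $k$ such that $\rho|_{\pi_1(X')}$ is a direct factor of $R^ka_*\BC$. In particular, $\rho$ is of geometric origin.
\end{cor}

\begin{proof}
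We have $\delta(\bar\rho)=\delta(\rho)$ and $d(\PGL_n)=\rk\PGL_n=n-1$. The first claim follows from Theorem~\ref{theo:projective} in the first case and from Proposition~\ref{prop:criterion} in the second.

Let $G_F$ and $D=\prod_\sigma D_\sigma$ be the resulting data, and let $\widetilde{G}_F$ be the simply connected cover of $G_F$. The cokernel of $\widetilde{G}_F(F)\ra G_F(F)$ is abelian and killed by $n$, and $\pi$ is finitely generated. Since the centre of $\SL_n$ is finite, a subgroup of finite index of $\pi$ is therefore mapped by $\rho$ into an arithmetic subgroup of $\widetilde{G}_F(F)$.

As $G_F$ is of type $A$, there is a Shimura datum of Hodge type with derived group $\Res_{F/\BQ}\widetilde{G}_F$ and with $D$ as a connected component \cite[2.3.10]{Del79}. After passing to a further finite cover $X'$, we pull back its universal abelian scheme. The first cohomology of this pullback is defined by a faithful self-dual representation $W$ of $\Res_{F/\BQ}\widetilde{G}_F$. Every irreducible complex representation of this semisimple group is a direct factor of some $W_\BC^{\otimes k}$. We apply this to the standard representation of the factor $\SL_n$ attached to the given embedding of $F$. By the K\"unneth formula, $\rho|_{\pi_1(X')}$ is a direct factor of the $k$-th cohomology of the $k$-th fibre power $A$ of the abelian scheme.

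Finally, $\rho$ is a direct factor of the representation induced from $\rho|_{\pi_1(X')}$. It is thus a direct factor of the cohomology of the smooth projective family $A\ra X$.
\end{proof}

\section{Fibres of period maps}\label{sec:fibres}

\subsection{The dichotomy}

In this subsection, $\rho$ is of Hodge type and quasi-unipotent at infinity, and its period map $\varphi:\wX\ra G/P$ is not constant. Let $r$ be the generic rank of $\varphi$. The locus where the rank equals $r$ is the preimage of a dense Zariski open subset of $X$. For a point $x$ of this subset, the fibre of $\varphi$ defines a germ $U_x$ of submanifold of $X$ at $x$, of codimension $r$. We write $Z_x$ for its Zariski closure. We say that $U_x$ is \emph{algebraic} if $\dim Z_x=\dim U_x$.

\begin{theo}\label{theo:fibres}
Exactly one of the following holds.
\begin{enumerate}[label={\upshape(\roman*)}]
\item \label{fib_alg} We have $\delta(\rho)=r$, and $U_x$ is algebraic for very general $x$.
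\item \label{fib_shim} We have $\delta(\rho)>r=\dim G/P$, and $U_x$ is Zariski dense in $X$ for very general $x$. The period domain $D_1$ of $\rho$ is Hermitian, and $\rho$ is of Shimura type. More precisely, a finite \'etale cover of $X$ maps to a Shimura variety $\Lambda\backslash(D_1\times D')$ with $\dim D'>0$, in such a way that $\varphi$ is the composite $\wX\ra D_1\times D'\ra D_1$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose a covering family with finite monodromy whose fibres have codimension $\delta(\rho)$. Let $x\in X^\vg$ be a point where $\varphi$ has rank $r$ and which lies on a fibre $Z$ of this family. By the theorem of the fixed part, $\varphi$ is constant on the germ of $Z$ at $x$. This germ is therefore contained in $U_x$, and $\delta(\rho)\geq r$. If equality holds, the two germs coincide and we are in case \ref{fib_alg}.

Assume now that $\delta(\rho)>r$. Then $\codim Z_x\leq r<\delta(\rho)$, so the monodromy of $\rho$ on $Z_x$ is Zariski dense by Corollary~\ref{cor:dense}. We apply Theorem~\ref{theo:AS} on $Z_x^\sm$, to a small ball in a representative of $U_x$, with $Y$ a point. This gives
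\[
\dim X-r\leq\dim Z_x-\dim G/P.
\]
Since $r\leq\dim G/P$, we deduce that $Z_x=X$ and $r=\dim G/P$. As $P\neq G$, it follows that
\[
\delta(\rho)>\dim G/P\geq d(G).
\]
Theorem~\ref{theo:VHS} now provides the morphism to a Shimura variety $\Lambda\backslash(D_1\times D')$, where $D'$ is the product of the other factors $D_\sigma$. If $D'$ were a point, then $U_x$ would be a germ of a fibre of this morphism, hence algebraic. This is impossible, because $Z_x=X$ and $r>0$.
\end{proof}

\subsection{Transversely Hermitian foliations}

On a Shimura variety $\Lambda\backslash(D_1\times D')$, the fibres of the projection to $D_1$ define a foliation, which we call \emph{tautological}.

\begin{cor}\label{cor:foliations}
Let $X$ be projective and let $D_1$ be an irreducible bounded symmetric domain. Let $\mathcal{F}$ be the (possibly singular) foliation of $X$ defined by a generically submersive holomorphic map $\wX\ra D_1$, equivariant for a Zariski dense homomorphism $\pi\ra\Aut(D_1)^0$. Then one of the following holds.
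\begin{enumerate}[label={\upshape(\roman*)}]
\item The leaf of $\mathcal{F}$ through a very general point is algebraic.
\item On a finite \'etale cover of $X$, the foliation $\mathcal{F}$ is the pullback of the tautological foliation along a morphism to a Shimura variety $\Lambda\backslash(D_1\times D')$ with $\dim D'>0$.
\end{enumerate}
\end{cor}

\begin{proof}
The complexification $G$ of $\Aut(D_1)^0$ is simple and adjoint. The domain $D_1$ carries a homogeneous polarised variation of Hodge structure on $\fg$, whose period map is the Borel embedding \cite[\S 1.1]{Del79}. Its pullback to $\wX$ descends to $X$, and we apply Theorem~\ref{theo:fibres}.
\end{proof}

\appendix

\section{The Ax--Schanuel inequality}\label{sec:AS}

The following statement is a form of the main theorem of \cite{BCFN}. The argument is due to the authors of that paper. We include it because the case we need has a short proof.

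\begin{theo}\label{theo:AS}
Let $Z$ be a smooth connected variety, let $H$ be a connected linear algebraic group with $[\fh,\fh]=\fh$, and let $\tau:\pi_1(Z)\ra H(\BC)$ be Zariski dense. Let $\varphi:\widetilde{Z}\ra H/H_0$ be an algebraic developing map and let $Y\subset H/H_0$ be an irreducible locally closed subvariety. Let $U\subset\widetilde{Z}$ be a connected locally closed complex submanifold with $\varphi(U)\subset Y$ and with Zariski dense image in $Z$. Then
\[
\dim U\leq\dim Z-\codim Y.
\]
\end{theo}

\begin{proof}
After shrinking $U$, we embed it in $\CP=\CP_\tau$ by $x\mapsto[x,1]$. The form $\omega$ vanishes on $U$. Let $W$ be the Zariski closure of $U$ in $\CP$. It is irreducible and dominates $Z$. The map $\Phi$ is equivariant, and $U\subset\Phi^{-1}(Y)$. Hence
\[
\dim W\leq\dim\Phi^{-1}(Y)=\dim Z+\dim H-\codim Y.
\]
It is therefore enough to prove that $\dim W\geq\dim U+\dim H$.

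Let $W^\circ\subset W$ be a smooth dense Zariski open subset on which $\omega:TW^\circ\ra\fh$ has constant rank $e$. The set $U^\circ=U\cap W^\circ$ is the complement of a proper analytic subset of $U$. It is thus connected, and Zariski dense in $W$. Its tangent bundle lies in $\ker\omega$, so $\dim W\geq\dim U+e$. We must show that $e=\dim H$.

The form $\omega$ satisfies $d\omega(\xi,\eta)=-[\omega(\xi),\omega(\eta)]$. If $\xi$ is a local vector field on $W^\circ$ with $\omega(\xi)=0$, Cartan's formula shows that the flow of $\xi$ preserves $\omega$. So the differential of the algebraic map
\[
W^\circ\ra\mathrm{Gr}(e,\fh),\qquad w\mapsto\omega(T_wW),
\]
vanishes on $\ker\omega$. This map is then constant on $U^\circ$, and hence on $W^\circ$. Let $\fk$ be its value. Given $a,b\in\fk$, choose local vector fields with $\omega(\xi)=a$ and $\omega(\eta)=b$. Then $[a,b]=\omega([\xi,\eta])\in\fk$. So $\fk$ is a Lie subalgebra of $\fh$.

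Let $K$ be the smallest algebraic subgroup of $H$ whose Lie algebra $\fk'$ contains $\fk$. In local coordinates $[x,h]$ on $W^\circ$, the form $h^{-1}dh$ takes values in $\fk'$, so the coset $hK$ is locally constant. Let $W'$ be the closure of the image of $W$ in the flat bundle $\CP/K$. By generic smoothness, $W'$ is generically tangent to the horizontal foliation. As it dominates $Z$, it is a horizontal finite \'etale cover over some dense open subset of $Z$. Its fibre is then a non-empty finite subset of $H/K$ which is stable under the monodromy. Since the monodromy is Zariski dense and $H$ is connected, we get $K=H$.

By a theorem of Chevalley \cite[Corollary 7.9]{Bor91}, we have $[\fk',\fk']=[\fk,\fk]$. Therefore $\fh=[\fh,\fh]=[\fk,\fk]\subset\fk$, and $e=\dim H$.
\end{proof}

\begin{thebibliography}{BKU24}

\bibitem[Bak26]{Bak26} B.~Bakker, \emph{Non-abelian Hodge theory for non-proper varieties and the linear Shafarevich conjecture}, arXiv:2603.23467.

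\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[BKU24]{BKU24} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[Bor72]{Bor72} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[Bor91]{Bor91} A.~Borel, \emph{Linear algebraic groups}, second edition, Grad. Texts in Math. 126, Springer, 1991.

\bibitem[BT19]{BT19} B.~Bakker and J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem[BU23]{BU23} G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197 (2023).

\bibitem[Cam94]{Cam94} F.~Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994).

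\bibitem[CS08]{CS08} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[CT]{CT} B.~Claudon and F.~Touzet, \emph{Structure of K\"ahler foliations with negative transverse Ricci curvature}, arXiv preprint.

\bibitem[Del70]{Del70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979).

\bibitem[Del87]{Del87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

\bibitem[DM86]{DM86} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

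\bibitem[EG18]{EG18} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

\bibitem[JZ00]{JZ00} J.~Jost and K.~Zuo, \emph{Harmonic maps into Bruhat--Tits buildings and factorizations of $p$-adically unbounded representations of $\pi_1$ of algebraic varieties, I}, J. Algebraic Geom. 9 (2000).

\bibitem[Kol93]{Kol93} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[KP22]{KP22} C.~Klevdal and S.~Patrikis, \emph{$G$-cohomologically rigid local systems are integral}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[LS18]{LS18} A.~Langer and C.~Simpson, \emph{Rank $3$ rigid representations of projective fundamental groups}, Compos. Math. 154 (2018).

\bibitem[Moc06]{Moc06} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).

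\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sim91]{Sim91} C.~Simpson, \emph{The ubiquity of variations of Hodge structure}, Proc. Sympos. Pure Math. 53 (1991).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Tou16]{Tou16} F.~Touzet, \emph{On the structure of codimension $1$ foliations with pseudoeffective conormal bundle}, in Foliation theory in algebraic geometry, Springer, 2016.

\bibitem[Ver76]{Ver76} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[Vin71]{Vin71} E.~B.~Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

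\bibitem[Zuo94]{Zuo94} K.~Zuo, \emph{Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds}, Invent. Math. 118 (1994).

\bibitem[Zuo99]{Zuo99} K.~Zuo, \emph{Representations of fundamental groups of algebraic varieties}, Lecture Notes in Math. 1708, Springer, 1999.

\end{thebibliography}

\end{document}
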